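# Algebraic homotopy classes of rational curves on rational varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective rational, or retract rational, variety over an infinite field. We show that the scheme of pointed morphisms $\mathbf P^1\to X$, stabilized by gluing rational curves at the base point, has the $\mathbf A^1$-homotopy type of the loop space $\Omega^{\mathbf P^1}X$. In particular, stable naive homotopy classes of rational curves coincide with $\mathbf A^1$-homotopy classes. Over an algebraically closed field of characteristic zero, we deduce that rationally equivalent very free curves can be joined, after gluing, by rational families of rational curves.

## 1. Introduction

The homotopy theory of Morel and Voevodsky [MV] attaches to two pointed smooth varieties $V$ and $X$ a set $[V,X]^{\mathbf A^1}$. Its definition says little about actual morphisms from $V$ to $X$. These are classified by the set $[V,X]^{\mathrm N}$ of *naive* homotopy classes, in which two pointed morphisms are identified when a chain of families parametrized by $\mathbf A^1$ joins them.

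Cazanave [Caz] compared the two sets for $V=X=\mathbf P^1$. He defined an addition of rational functions and proved that $[\mathbf P^1,\mathbf P^1]^{\mathbf A^1}$ is the group completion of $[\mathbf P^1,\mathbf P^1]^{\mathrm N}$. He also treated $X=\mathbf P^d$, and asked whether the two additions can be compared on the spaces of morphisms themselves.

The topological model is Segal's theorem [Se] that spaces of complex rational functions approximate $\Omega^2S^2$. It was extended to flag varieties [BHMM] and toric varieties [Gu], and Cohen, Jones and Segal [CJS] asked for which targets it holds. We consider the same question in $\mathbf A^1$-homotopy theory.

The method of [Caz] is to compute both sides, which is out of reach for a general rational variety. There is not even an addition on naive classes: if two lines of a cubic surface meet at the base point, no pointed morphism from $\mathbf P^1$ has the class of their sum. What survives is the operation of *gluing* one large curve $\gamma$ to all curves of bounded degree at once. It corresponds to a self-equivalence $T_\gamma$ of $\Omega^{\mathbf P^1}X$.

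Our main result is that gluing accounts for the whole difference between naive and $\mathbf A^1$-homotopy. Precise statements are given in theorem 3.4, corollary 3.5 and theorem 3.9.

**Theorem 1.1.** *Let $X$ be a pointed smooth projective retract rational variety over an infinite field. Let $\mathcal F_{\le d}$ be the scheme of pointed morphisms $\mathbf P^1\to X$ of degree at most $d$.*

1. *For every $\xi\in[\mathbf P^1,X]^{\mathbf A^1}$, some $T_\gamma\xi$ is the class of a morphism.*
2. *Two pointed morphisms are $\mathbf A^1$-homotopic if and only if they become naively homotopic after the same gluing.*
3. *There is a sequence of gluings along which the canonical maps induce an $\mathbf A^1$-weak equivalence*
$$\operatorname{hocolim}\big(\mathcal F_{\le d_1}\to\mathcal F_{\le d_2}\to\cdots\big)\xrightarrow{\ \simeq\ }\Omega^{\mathbf P^1}X .$$

No group action or cell decomposition is assumed. We do not prove that repeated gluing of a single curve suffices in (3). Nor is there a stability range in general: for $X=\mathbf P^1$ over $\mathbf R$, the signature of a rational function is bounded by its degree, while that of an $\mathbf A^1$-homotopy class is not.

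The theorem has a consequence whose statement involves no homotopy theory.

**Theorem 1.2.** *Suppose moreover that the field is algebraically closed of characteristic zero. Two very free pointed curves have the same class in $\mathrm{CH}_1(X)$ if and only if, after the same gluings, a chain of rational curves joins them in the scheme of pointed morphisms.*

Kollár and Tian [KT] proved a result of this kind for algebraic equivalence and stable maps. For a complex rational threefold, a class in $\mathrm{CH}_1$ is determined by its homology class and Abel–Jacobi invariant [BS]. Theorem 1.2 is then a stable form of the expectation that Abel–Jacobi maps on spaces of rational curves have rationally connected fibres; compare [Cas].

Several tools have classical origins. Sprays and their rescaling are due to Gromov [Gr]. Appendix A adapts to nonlinear targets the patching of Quillen and Suslin [Q, Su] and the étale descent of Lindel [Li]. Lemma A.2 is a polynomial version of a result of Banecki [Ba]. The addition of a high power of the coordinate is borrowed from Voevodsky's cancellation theorem [Vo]. Naive connectedness of the varieties considered here was proved by Balwe and Rani [BR].

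### Overview

- Section 2 describes $\Omega^{\mathbf P^1}X$ by polynomial paths. It states two propositions about morphisms from affine schemes, whose proofs are postponed.
- Section 3 contains the main argument. Gluing is defined in §3.1. The main theorem is stated in §3.2 and proved in §3.3, and §3.4 passes to the limit.
- Section 4 deduces theorem 1.2.

The postponed proofs occupy two appendices.

- Appendix A shows that every path is induced by a spray defined over the base field.
- Appendix B compares naive and $\mathbf A^1$-homotopies for affine sources.

## 2. Rational curves and naive homotopies

Throughout, $k$ is an infinite field and rings are $k$-algebras. The variety $X$ is smooth, projective and connected, with a base point $x_0\in X(k)$. It is *retract rational*: some rational map $\mathbf A^N\dashrightarrow X$ has a rational section.

### 2.1. Paths

Let $G$ be a functor from rings to sets. A *path* over $R$ is an element of $G(R[t])$. The simplicial set $\operatorname{Sing}G(R)$ has $m$-simplices $G(R[\Delta^m])$, where $R[\Delta^m]=R[t_0,\dots,t_m]/(\sum t_i-1)$. Its components are the naive homotopy classes.

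We identify simplicial sets with their realizations when speaking of homotopies. A simplicial map $K\to\operatorname{Sing}G(R[t_1,\dots,t_r])$ naturally induces a map $K\times[0,1]^r\to\operatorname{Sing}G(R)$. A *finite complex* is a finite ordered simplicial complex.

Every quasi-projective scheme $Z$ has a *Jouanolou device*, that is, an affine scheme $J\to Z$ which is a torsor under a vector bundle [Jo]. Such torsors are trivial over affine schemes, which gives the following property.

**(J)** Given a point of $Z(R)$ and an ideal $I$, every lift to $J(R/I)$ extends to a lift to $J(R)$.

In particular, $\operatorname{Sing}J(R)\to\operatorname{Sing}Z(R)$ is a trivial Kan fibration. We fix a device $\pi:Y\to X$ and a point $y_0\in Y(k)$ above $x_0$. The variety $Y$ is smooth, affine and geometrically integral.

**Lemma 2.1 (rescaling).** *Let $Z$ be either $X$ or an affine scheme of finite type. Let $e\in R$ be a non-zero-divisor and $W$ a tuple of variables. If $h\in Z(R[1/e][W])$ satisfies $h(0)\in Z(R)$, then for all large $M$ the point $h(e^MW)$ lies in $Z(R[W])$ and is congruent to $h(0)$ modulo $e$.*

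*Proof.* If $Z$ is affine, embed it in an affine space and clear the denominators of the nonconstant coefficients. If $Z=X$, first lift $h(0)$ and then $h$ to $Y$, using (J). ∎

### 2.2. Morphisms from affine schemes

**Definition 2.2.** A *chart* consists of a nonzero $e\in\mathcal O(Y)$ and morphisms $i:Y_e\to\mathbf A^N$ and $g:\mathbf A^N\to Y$ such that $g\circ i$ is the inclusion. A *spray* is a $k$-morphism $S:Y\times\mathbf A^N\times\mathbf A^1\to Y$ such that $S(y,w,0)=y$.

By rescaling, a chart gives for large $M$ a morphism
$$s:Y\times\mathbf A^N\to Y,\qquad s(y,v)=g\big(i(y)+e(y)^Mv\big),\qquad s(y,0)=y. \tag{2.1}$$

**Proposition 2.3.**

1. *Every point of $Y$ lies in a chart.*
2. *Let $A$ be a smooth algebra, $K$ a finite complex and $p:K\to\operatorname{Sing}Y(A[t])$ a simplicial map. There are a finite complex $K'$ over $K$, a spray $S$ and a simplicial map $w:K'\to\operatorname{Sing}\mathbf A^N(A)$ such that*
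$$p(t)=S(p(0),w,t)\quad\text{on }K'.$$
*The map $K'\to K$ is a weak equivalence over every subcomplex of $K$.*

**Proposition 2.4.** *Let $A$ be a smooth algebra.*

1. *For $m\ge1$, every point of $Y(A[t_1,\dots,t_m]/(t_1\cdots t_m))$ lifts to $Y(A[t_1,\dots,t_m])$. In particular, $\operatorname{Sing}Y(A)$ is a Kan complex.*
2. *Evaluation at $0$ and $1$ is a Kan fibration $\operatorname{Sing}Y(A[t])\to\operatorname{Sing}Y(A)^2$.*
3. *The map from $\operatorname{Sing}X(A)$ to the derived mapping space from $\operatorname{Spec}A$ to $X$ in $\mathbf A^1$-homotopy theory is a weak equivalence.*

These are proved in appendices A and B respectively. For a large class of homogeneous spaces, the last assertion is a theorem of Asok, Hoyois and Wendt [AHW].

### 2.3. The loop space

Let $z$ be the coordinate of $\mathbf P^1$, which is pointed at $\infty$. Put
$$R_0=R[z],\qquad R_\infty=R[z^{-1}],\qquad R_*=R[z,z^{-1}].$$
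We write $X(R_\infty)_\bullet$ for the set of points with value $x_0$ at $z=\infty$, and define $Y(R_\infty)_\bullet$ likewise using $y_0$.

Let $\mathcal F$ be the scheme of pointed morphisms $\mathbf P^1\to X$. After fixing an ample line bundle, it is the union of the open and closed quasi-projective subschemes $\mathcal F_{\le d}$.

Denote by $E_0(R)$, $E_\infty(R)$ and $E_*(R)$ the results of applying $\operatorname{Sing}$ to the functors $X(R_0)$, $X(R_\infty)_\bullet$ and $X(R_*)$. The first two are contained in the third, and
$$E_0(R)\cap E_\infty(R)=\operatorname{Sing}\mathcal F(R).$$
The space $E_\infty(R)$ is contracted to $x_0$ by the paths $\nu\mapsto a(z/\nu)$.

**Definition 2.5.** Let $\Omega(R)$ be the space of continuous paths in $E_*(R)$ which start in $E_\infty(R)$ and end in $E_0(R)$. Constant paths give a map
$$\kappa:\operatorname{Sing}\mathcal F(R)\to\Omega(R).$$
Let $\mathcal Q(R)$ be the set of $p\in Y(R_*[t])$ such that $p(0)\in Y(R_\infty)_\bullet$ and $\pi p(1)\in X(R_0)$. Sending $p$ to $\pi p$ gives a map
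$$j:\operatorname{Sing}\mathcal Q(R)\to\Omega(R).$$

**Lemma 2.6.** *Let $A$ be smooth. Then $\Omega(A)$ is naturally equivalent to the derived mapping space from $\operatorname{Spec}A$ to $\Omega^{\mathbf P^1}X$, and $\kappa$ is the canonical map. Moreover, $\operatorname{Sing}\mathcal Q(A)$ is a Kan complex and $j$ is a weak equivalence.*

*Proof.* Use Zariski descent for the standard cover of $\mathbf P^1_A$, and proposition 2.4 (3) on its pieces. The base point condition replaces the term $\operatorname{Sing}X(A_\infty)$ by the contractible space $E_\infty(A)$. The mapping space is therefore the homotopy fibre product of $E_\infty\to E_*\leftarrow E_0$, which is $\Omega(A)$.

Let $\tilde E_\infty$ and $\tilde E_*$ be the analogous spaces for $Y$. By proposition 2.4 (2), $\operatorname{Sing}\mathcal Q(A)$ is a homotopy fibre product of
$$\tilde E_\infty\to\tilde E_*\leftarrow\tilde E_*\times_{E_*}E_0,$$
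and it fibres over the product of the outer terms. By (J), this diagram is termwise equivalent to the previous one.

It remains to see that the outer terms are Kan complexes. For $\tilde E_\infty$, apply proposition 2.4 (1) with $z^{-1}$ among the variables. The other term fibres over $E_0$, which is a retract of the Kan complex $\operatorname{Sing}Y(A_0)$. ∎

## 3. Homotopy classes of rational curves

We first define gluing and identify its effect on $\Omega$. We then show that a suitable gluing turns any finite family of elements of $\mathcal Q$ into a family of curves.

### 3.1. Gluing of rational curves

**Definition 3.1.** A *gluing datum* is a $k$-morphism $\sigma:Y\times\mathbf A^1\to Y$ such that $\sigma(y,0)=y$ and the rational map $\pi\sigma:Y\times\mathbf P^1\dashrightarrow X$ is defined at $(y_0,\infty)$, with value $x_0$. For $n\ge1$ it determines the curve
$$\gamma_n(z)=\pi\sigma(y_0,z^n),\qquad \gamma_n(0)=\gamma_n(\infty)=x_0 .$$

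A *model* of $\mathcal F_{\le d}$ is a Jouanolou device $J=\operatorname{Spec}\Lambda\to\mathcal F_{\le d}$, together with a lift $a\in Y(\Lambda_\infty)_\bullet$ of the universal curve $f$. Such a lift exists by (J). Viewed as a constant path, $a$ defines a map $J\to\mathcal Q$ whose composite with $j$ is $\kappa$.

For every $n\geq1$, the point $\pi\sigma(a,z^n)$ lies in $X(\Lambda_\infty)_\bullet$, because $(a,z^n)$ takes the value $(y_0,\infty)$ at $z=\infty$. For large $n$, rescaling with $e=z$ gives
$$\pi\sigma(a,\mu z^n)\in X(\Lambda_0[\mu]). \tag{3.1}$$
For these $n$ we obtain the *gluing map*
$$\sigma_n:J\to\mathcal F,\qquad \sigma_nf=\pi\sigma(a,z^n).$$
The fibres of $J\to\mathcal F_{\le d}$ are affine spaces, so the naive class of $\sigma_nf$ does not depend on the point of $J$ chosen above $f$.

**Remark 3.2.** The curve $\sigma_nf$ is a smoothing of the union of $f$ and $\gamma_n$. Indeed, $\pi\sigma(a,(\epsilon z)^n)$ is a morphism on the blow-up of $\mathbf P^1_z\times\mathbf A^1_\epsilon$ at $(\infty,0)$. Its fibre at $\epsilon=1$ is $\sigma_nf$. Its fibre at $\epsilon=0$ consists of $f$ and $\gamma_n$, attached at $f(\infty)=\gamma_n(0)$. In particular,
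$$[\sigma_nf]=[f]+[\gamma_n]\quad\text{in }\mathrm{CH}_1(X).$$
Cazanave's formula $z\oplus f=z-1/f$ is an operation of the same nature.

Let $\gamma\in\mathcal F(k)$ satisfy $\gamma(0)=x_0$. For $\omega\in\Omega(R)$, define $T_\gamma\omega$ as the concatenation of three paths:

- a fixed path from $\gamma$ to $x_0$, in the contractible subspace of $E_0(k)$ formed by the maps sending $0$ to $x_0$;
- the path from $x_0$ to $\omega(0)$ given by the contraction of $E_\infty(R)$;
- the path $\omega$.

Since $E_\infty(R)$ is contractible, $\Omega(R)$ is equivalent to its subspace of paths starting at any chosen point of $E_\infty(R)$. Hence $T_\gamma$ is a weak equivalence. It may be thought of as addition of $\gamma$, combined with transport of the base point along $\gamma$; compare [Caz, appendix B].

**Lemma 3.3.** *The map $T_{\gamma_n}j$ is homotopic, naturally in $R$, to the map sending $p$ to the path $\pi\sigma(p(0),\mu z^n)$, with $\mu$ running from $1$ to $0$, followed by $\pi p$. Consequently there is a natural homotopy*
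$$\kappa\,\sigma_n\simeq T_{\gamma_n}\kappa:\operatorname{Sing}J(R)\to\Omega(R).$$

*Proof.* Put $a=p(0)$ and consider the square $(\nu,\mu)\mapsto\pi\sigma(a(z/\nu),\mu z^n)$. Its side $\mu=1$ lies in $E_\infty$. The path $(0,1)\to(0,0)\to(1,0)$ gives the first two paths in the definition of $T_{\gamma_n}$. It deforms to $(1,1)\to(1,0)$, with its origin staying on the side $\mu=1$. This proves the first assertion.

If $p$ comes from $J$, the resulting path lies in $E_0$ by (3.1). It can therefore be shrunk to its origin $\sigma_nf$. ∎

### 3.2. The main theorem

**Theorem 3.4.** *Let $A$ be a smooth algebra and $K$ a finite complex.*

1. *Let $\xi:K\to\Omega(A)$ be a continuous map. There is a gluing datum $\sigma$ such that, for all large $n$, the map $T_{\gamma_n}\xi$ is homotopic to $\kappa F$ for some $F:K\to\operatorname{Sing}\mathcal F(A)$.*
2. *Let $J$ be a model of $\mathcal F_{\le d}$, and let $F_0,F_1:K\to\operatorname{Sing}J(A)$ be continuous maps with $\kappa F_0\simeq\kappa F_1$. There is a gluing datum $\sigma$ such that $\sigma_nF_0\simeq\sigma_nF_1$ in $\operatorname{Sing}\mathcal F(A)$ for all large $n$.*

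Taking $A=k$ and $K$ a point, and using lemma 3.3, we obtain the analogue of Cazanave's theorem.

**Corollary 3.5.** *Every element of $[\mathbf P^1,X]^{\mathbf A^1}$ has the form $T_{\gamma_n}^{-1}\kappa(f)$ with $f\in\mathcal F(k)$. Two curves $f,f'\in\mathcal F(k)$ have the same class in $[\mathbf P^1,X]^{\mathbf A^1}$ if and only if $\sigma_nf$ and $\sigma_nf'$ are naively homotopic for some gluing map $\sigma_n$.*

### 3.3. Proof of theorem 3.4

By proposition 2.3, a path $p\in\mathcal Q$ is induced by a spray whose parameters are Laurent polynomials in $z$. Its end $\pi p(1)$ can fail to be a pointed family of curves only because these parameters have poles at $\infty$. We dominate those poles by a fixed pole of higher order.

#### 3.3.1. Absorbing a spray

**Lemma 3.6.** *There are a morphism $\rho:Y\times\mathbf A^1\to Y$ with $\rho(y,0)=y$ and a nonzero $\delta\in\mathcal O(Y)$ such that $\pi\rho$ extends to $Y_\delta\times\mathbf P^1$, sending $Y_\delta\times\infty$ to $x_0$.*

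*Proof.* Take a chart around $y_0$, and let $\eta$ be the generic point of $Y$. The path $\pi g((1-t)i(\eta)+t\,i(y_0))$ over $k(Y)$ extends to $\mathbf P^1$, since $X$ is proper. Change the coordinate so that $t=0,1$ become $0,\infty$, and spread out. We get a morphism $Y_\delta\times\mathbf P^1\to X$ equal to $\pi$ at $0$ and to $x_0$ at $\infty$.

By (J), its restriction to $Y_\delta\times\mathbf A^1$ lifts to a path in $Y$ starting at $y$. Rescaling by a power of $\delta$ gives $\rho$. ∎

**Lemma 3.7.** *Let $S:Y\times\mathbf A^N\to Y$ be a morphism with $S(y,0)=y$. There is a morphism $\Sigma:Y\times\mathbf A^N\times\mathbf A^1\to Y$ such that $\Sigma(y,W,0)=S(y,W)$ and the rational map*
$$Y\times\mathbf A^N\times\mathbf P^1\dashrightarrow X,\qquad (y,W,\zeta)\mapsto\pi\Sigma(y,\zeta W,\zeta)$$
*is defined at $(y_0,0,\infty)$, with value $x_0$.*

*Proof.* Take a chart with $e(y_0)=1$, and let $s$ be as in (2.1). The polynomial $P(v,W)=\delta(S(g(v),W))$ is nonzero, because $P(v,0)=\delta(g(v))$ and $g$ is dominant. Let $m$ be its degree. Choose a rational point $(c,c')$ at which its homogeneous part $P_m$ does not vanish, and put
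$$\Sigma_1(y,W,\zeta)=S\big(s(y,\zeta c),\,W+\zeta c'\big).$$

Let $\mathcal O$ be the local ring at $(y_0,0,\infty)$, let $\tau=1/\zeta\in\mathcal O$, and let $y_1=\Sigma_1(y,\zeta W,\zeta)\in Y(\mathcal O[1/\tau])$. Then
$$\tau^m\delta(y_1)=\tau^mP\big(i(y)+\zeta e(y)^Mc,\ \zeta(W+c')\big)$$
belongs to $\mathcal O$ and has value $P_m(c,c')\ne0$. Hence $y_1\in Y_\delta(\mathcal O[1/\tau])$.

By lemma 3.6, $\epsilon\mapsto\pi\rho(y_1,1/\epsilon)$ is a path over $\mathcal O[1/\tau]$ starting at $x_0$. By rescaling, for large $q$ its value at $\epsilon=\tau^q$ lies in $X(\mathcal O)$ and is congruent to $x_0$ modulo $\tau$. So $\Sigma=\rho(\Sigma_1,\zeta^q)$ has the required properties. ∎

The morphism $\sigma(y,\zeta)=\Sigma(y,0,\zeta)$ is then a gluing datum. Moreover, for any ring $R$, any $a\in Y(R_\infty)_\bullet$ and any $W\in R_*^N$,
$$\pi\Sigma(a,W,z^n)\in X(R_\infty)_\bullet\qquad\text{for } n>\max(0,\deg_zW). \tag{3.2}$$
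Indeed, $(a,z^{-n}W,z^n)$ takes the value $(y_0,0,\infty)$ at $z=\infty$.

#### 3.3.2. From paths to curves

**Proposition 3.8.** *Let $A$ be smooth and let $L\subset K$ be finite complexes. Let $p:K\to\operatorname{Sing}\mathcal Q(A)$ be a simplicial map whose restriction to $L$ consists of constant paths, and put $a=p(0)$. There is a gluing datum $\sigma$ such that, for all large $n$, there is a continuous map $F:K\to\operatorname{Sing}\mathcal F(A)$ with*
$$\kappa F\simeq T_{\gamma_n}jp\qquad\text{and}\qquad F|_L\simeq\pi\sigma(a,z^n)\ \text{ in }\operatorname{Sing}\mathcal F(A).$$

*Proof.* Apply proposition 2.3 (2) to the smooth algebra $A_*$. After replacing $(K,L)$ by a homotopy equivalent pair, we have $p(t)=S(a,w,t)$. Apply lemma 3.7 to $S$, with $W=(w,t)$. This gives $\Sigma$ and $\sigma$. The formula
$$\Phi(\lambda,t,\mu)=\pi\Sigma\big(a,(\lambda w,t),\mu z^n\big)$$
defines a map $K\times[0,1]^3\to E_*(A)$.

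Since $K$ has finitely many nondegenerate simplices, the following hold for all large $n$.

(a) The face $\mu=1$ is mapped to $E_\infty$. This is (3.2).

(b) The edge $\lambda=t=1$ is mapped to $E_0$. This follows by rescaling the last variable of $\Sigma$, because $\Phi(1,1,0)=\pi p(1)$ is regular at $z=0$.

(c) Over $L$, the faces $\lambda=1$ and $t=0$ are mapped to $E_0$. The argument is the same, because there $\Phi(1,t,0)=\Phi(\lambda,0,0)=\pi p(1)$.

By (a) and (b), the map $F=\Phi(1,1,1)$ takes values in $\operatorname{Sing}\mathcal F(A)$. By (a) and (c), the edges
$$(1,1,1)\to(1,0,1)\to(0,0,1)$$
give a homotopy in $\operatorname{Sing}\mathcal F(A)$ from $F|_L$ to $\pi\sigma(a,z^n)$.

Every path in the cube from the face $\mu=1$ to the edge $\lambda=t=1$ defines a map $K\to\Omega(A)$. These paths form a convex set, so all the resulting maps are homotopic. The constant path at $(1,1,1)$ gives $\kappa F$. Now consider
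$$(0,0,1)\to(0,0,0)\to(1,0,0)\to(1,1,0).$$
Its three segments give $\pi\sigma(a,\mu z^n)$, the constant path $\pi a$, and $\pi p$. By lemma 3.3, the corresponding map is homotopic to $T_{\gamma_n}jp$. ∎

#### 3.3.3. End of the proof

For part (1) of theorem 3.4, lemma 2.6 gives a simplicial map $p:K\to\operatorname{Sing}\mathcal Q(A)$ with $jp\simeq\xi$. Apply proposition 3.8 with $L$ empty.

For part (2), we may assume after subdividing $K$ that $F_0$ and $F_1$ are simplicial. Their composites with $J\to\mathcal Q$ are simplicially homotopic, by lemma 2.6. Apply proposition 3.8 to this homotopy and the pair $(K\times\Delta[1],K\times\{0,1\})$. The resulting map is a homotopy whose ends are homotopic to $\sigma_nF_0$ and $\sigma_nF_1$. ∎

### 3.4. Comparing the space of curves and the loop space

A gluing map $\sigma_n:J\to\mathcal F$ lands in some $\mathcal F_{\le d'}$. As $J$ is affine, it lifts to any model $J'$ of $\mathcal F_{\le d'}$. A *gluing sequence* is a diagram $J_1\to J_2\to\cdots$ of such lifts. Let $T_1,T_2,\dots$ be the associated self-equivalences of $\Omega$. The homotopies of lemma 3.3 give a map, natural in $R$,
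$$\kappa_\infty:\operatorname{hocolim}_i\operatorname{Sing}J_i(R)\longrightarrow\operatorname{hocolim}\big(\Omega(R)\xrightarrow{T_1}\Omega(R)\xrightarrow{T_2}\cdots\big)\simeq\Omega(R).$$

**Theorem 3.9.** *There is a gluing sequence for which $\kappa_\infty$ is a weak equivalence on every smooth algebra. In particular, it induces an $\mathbf A^1$-weak equivalence $\operatorname{hocolim}_i\mathcal F_{\le d_i}\simeq\Omega^{\mathbf P^1}X$.*

Here a possibly singular scheme is viewed as a presheaf on smooth schemes.

*Proof.* Suppose first that $k$ is countable. Call a *problem at stage $i$* a set of data as in part (1) of theorem 3.4, or as in part (2) with $J=J_i$. Up to isomorphism and homotopy, each stage has countably many problems. The gluing maps and the $T_i$ carry a problem to one of the same type at every later stage.

We build the sequence inductively, enumerating the problems of each stage when that stage is created. By a diagonal enumeration, every problem is selected at some stage $l$ not earlier than its own. We then carry it to stage $l$ and solve it by theorem 3.4, with $n$ large enough for $\sigma_n$ to be defined on $J_l$. We choose $d_{l+1}>d_l$ so that $\mathcal F_{\le d_{l+1}}$ receives $J_l$, as well as the map $F$ or the homotopy produced. These lift to $\operatorname{Sing}J_{l+1}$ by (J).

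For this sequence, $\kappa_\infty$ is bijective on free homotopy classes of maps from any finite complex. It is therefore bijective on $\pi_0$ and injective on all homotopy groups. It is also surjective on homotopy groups up to the action of $\pi_1$. This action is trivial, because $\mathbf P^1$ is a suspension and so $\Omega(A)$ is a loop space. Hence $\kappa_\infty$ is a weak equivalence.

For general $k$, choose a countable infinite subfield $k_0$ such that $k/k_0$ is separable and such that $X$, $Y$, the base points and the rational retraction are defined over $k_0$. A countable elementary subfield containing the relevant coefficients will do. Construct the sequence over $k_0$. Every smooth $k$-algebra is a filtered colimit of smooth $k_0$-algebras, and the homotopy groups of both sides of $\kappa_\infty$ commute with filtered colimits of rings. This proves the first assertion.

The second follows from lemma 2.6, since weak equivalences on smooth affine schemes are local weak equivalences. ∎

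This completes the proof of theorem 1.1.

## 4. A related computation: rational equivalence

In this section, $k$ is algebraically closed of characteristic zero. We prove theorem 1.2.

For a smooth variety $B$, let $\Pi(B)$ be the group $[B_+\wedge\mathbf P^1,X]^{\mathbf A^1}$. For $\xi,\xi'\in\Pi(k)$, write $\xi\approx\xi'$ if they are the values at $0$ and $1$ of an element of $\Pi(B)$, for some open $B\subset\mathbf A^1$. This is a congruence; let $\overline\Pi$ be the quotient group.

### 4.1. Transfers

Let $Z\subset\mathbf A^1_B$ be finite étale over $B$. Homotopy purity [MV, §3, theorem 2.23] and the form $dz$ identify $\mathbf P^1_B/(\mathbf P^1_B-Z)$ with $Z_+\wedge\mathbf P^1$. The collapse map then gives a map $\operatorname{tr}:\Pi(Z)\to\Pi(B)$, compatible with base change.

**Lemma 4.1.** *For $Z=\{z_1,\dots,z_m\}\subset\mathbf A^1(k)$, one has $\operatorname{tr}(\xi_1,\dots,\xi_m)\approx\xi_1\cdots\xi_m$. In particular, $\overline\Pi$ is abelian.*

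*Proof.* Let $\mathcal G$ be the simplicial loop space of $X$ in the $\mathbf A^1$-homotopy category. For $Z'$ closed in a smooth variety $O$, the group $[O-Z',\mathcal G]$ acts on the set of pointed classes $[O/(O-Z'),X]$. Elements which extend to $O$ fix the trivial class $*$. Acting on $*$ for $(O,Z')=(\mathbf A^1,0)$ identifies the group of pointed classes $[\mathbf G_m,\mathcal G]$ with $\Pi(k)$.

Given $g_1,\dots,g_m$ in this group, consider
$$g_1(z-z_1)\cdots g_m(z-z_m)\cdot *\ \in\ [\mathbf A^1/(\mathbf A^1-Z),X]=\Pi(k)^m .$$
Its transfer is $g_1\cdots g_m$. Indeed, replacing each $z_i$ by $\epsilon z_i$ gives a class whose support is finite over the $\epsilon$-line, hence an element of $\Pi(\mathbf A^1)=\Pi(k)$.

Its $i$-th component is $h_i\cdot g_i$, where $h_i=\prod_{l<i}g_l(z-z_l)$ is regular near $z_i$. We can thus choose the $g_i$ successively so that $h_i\cdot g_i=\xi_i$.

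Finally, replace each factor $g_l(z-z_l)$ of $h_i$ by $g_l(1+\epsilon(z-z_l-1))$. This is defined near $\{z_i\}\times B$ for an open $B\subset\mathbf A^1_\epsilon$ containing $0$ and $1$, and it is trivial at $\epsilon=0$. Hence $\xi_i\approx g_i$, which proves the formula. Commutativity follows because the ordering of $Z$ is arbitrary. ∎

**Lemma 4.2.** *Let $B$ be a dense open subset of a smooth projective scheme $\overline B$, and let $\alpha\in\Pi(B)$. The map $b\mapsto\alpha(b)$ induces a homomorphism $\mathrm{CH}_0(\overline B)\to\overline\Pi$.*

*Proof.* By the moving lemma [Le, part I, chapter II, §3.5], $\mathrm{CH}_0(\overline B)$ is generated by points of $B$, with relations coming from principal divisors on smooth projective curves $C\to\overline B$ which are supported above $B$. So we may assume that $\overline B$ is a curve.

Call a principal divisor *simple* if it is supported in $B$ and has multiplicities $\pm1$. By Riemann–Roch and Bertini, each point of $B$ occurs in a simple divisor whose other points avoid any prescribed finite set. Subtracting such divisors, we see that every principal divisor supported in $B$ is a sum of simple ones.

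A nonzero simple divisor is the difference of two reduced fibres of a morphism $\varphi:\overline B\to\mathbf P^1$. We may take these to be the fibres over $0$ and $1$. Choose a rational function which is regular on these fibres and separates their points. Over some open $B'\subset\mathbf A^1$ containing $0$ and $1$, it embeds $\varphi^{-1}(B')\subset B$ as a finite étale subscheme of $\mathbf A^1_{B'}$. Apply lemma 4.1 to the values of $\operatorname{tr}\alpha\in\Pi(B')$ at $0$ and $1$. ∎

### 4.2. Proof of theorem 1.2

Recall that $f\in\mathcal F(k)$ is *very free* if $f^*T_X$ is ample.

**Lemma 4.3.** *There is a homomorphism $\psi:\mathrm{CH}_1(X)\to\overline\Pi$ such that $\psi[f]=\kappa(f)$ in $\overline\Pi$ for every very free $f\in\mathcal F(k)$.*

*Proof.* A local section of $\pi$ and a chart give an affine neighbourhood $X^\circ$ of $x_0$ whose inclusion in $X$ factors through an affine space. The identity of $X$ thus factors through $X/X^\circ$ in the pointed homotopy category.

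Let $D$ be the reduced divisor $X-X^\circ$. Let $D^\circ$ be a smooth dense open subset of $D$ with trivial normal bundle, and put $X'=X^\circ\cup D^\circ$. The map
$$D^\circ_+\wedge\mathbf P^1\simeq X'/X^\circ\to X/X^\circ\to X$$
is an element $\alpha\in\Pi(D^\circ)$. Choose a projective resolution $\tilde D\to D$ which is an isomorphism over $D^\circ$. Define $\psi$ as the pullback $\mathrm{CH}_1(X)\to\mathrm{CH}_0(\tilde D)$ followed by the homomorphism of lemma 4.2.

Suppose that $f$ lands in $X'$ and meets $D^\circ$ transversally, at $z_1,\dots,z_m$. By naturality of purity, $\kappa(f)$ is the transfer of the classes $\alpha(f(z_i))$, each precomposed with a homothety of $\mathbf P^1$. Homotheties act trivially on $\overline\Pi$. Lemma 4.1 therefore gives $\kappa(f)=\psi[f]$ in $\overline\Pi$.

Now let $f$ be very free. Then $\mathcal F$ is smooth at $f$, and evaluation $\mathbf A^1\times\mathcal F\to X$ is smooth over the very free locus [Ko, II.3]. A general deformation of $f$ therefore avoids $D-D^\circ$, and is transversal to $D^\circ$ by generic smoothness.

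Choose a smooth curve $B\to\mathcal F$ through $f$ whose general point has these properties. On $\overline B$, the point $f$ is linearly equivalent to a divisor $\sum n_if_i$ supported at such general points. Then $[f]=\sum n_i[f_i]$ in $\mathrm{CH}_1(X)$. By lemma 4.2, we also have $\kappa(f)=\sum n_i\kappa(f_i)$ in $\overline\Pi$. The result follows. ∎

Suppose that very free curves $f_0$ and $f_1$ have the same class in $\mathrm{CH}_1(X)$. By lemma 4.3, there are an open $B\subset\mathbf A^1$ and $\xi\in\Pi(B)$ with $\xi(i)=\kappa(f_i)$ for $i=0,1$.

Theorem 3.4 (1), applied to $\mathcal O(B)$, gives a gluing $\sigma_n$ and a family $F:B\to\mathcal F$ with $\kappa F=T_{\gamma_n}\xi$. Hence $\kappa F(i)=\kappa(\sigma_nf_i)$ for $i=0,1$. Lift $F$ and the $\sigma_nf_i$ to a common model. Theorem 3.4 (2), with $K$ consisting of two points, gives a second gluing $\sigma'_{n'}$ after which $F(i)$ and $\sigma_nf_i$ are naively homotopic for both $i$. These homotopies and the family $\sigma'_{n'}F$ form the required chain.

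The converse follows from remark 3.2. ∎

## Appendix A. Sprays

We prove proposition 2.3.

### A.1. Polynomial points

Call a point $y\in Z(R)$ *polynomial* if $y=g(v)$ for some $k$-morphism $g:\mathbf A^N\to Z$ and some $v\in R^N$. In the next two lemmas, $Z$ is affine of finite type.

**Lemma A.1.** *Let $R\to R'$ be a morphism of domains. Let $q\in R$ have nonzero image and satisfy $R/q\cong R'/q$. Suppose that $y\in Z(R')$ is polynomial over $R'[1/q]$. Then there are $F\in Z(R[W])$ and $w\in R'^N$ such that $F(w)=y$ and $F\equiv y$ modulo $q$.*

*Proof.* By induction, $R/q^n\cong R'/q^n$ for all $n$. Hence $R[1/q]/R\cong R'[1/q]/R'$.

Write $y=g(v)$. For large $M$, the point $g(v+q^MW)$ lies in $Z(R'[W])$ and is congruent to $y$ modulo $q$. Write $v=v_0+q^Mw$ with $v_0\in R[1/q]^N$ and $w\in R'^N$. The coefficients of $F=g(v_0+q^MW)$ lie in $R[1/q]$ and map into $R'$, so they lie in $R$. ∎

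**Lemma A.2.** *Let $A$ be a smooth domain. If $y\in Z(A)$ is polynomial over the fraction field, then it is polynomial Zariski locally on $\operatorname{Spec}A$.*

*Proof.* The point $y$ is polynomial outside a reduced divisor $D$. Fix a closed point of $D$.

Gabber's presentation lemma [CHK, theorem 3.1.1] gives a neighbourhood $U$ of this point, an étale map $(x',x_d):U\to\mathbf A^{d-1}\times\mathbf A^1$, and an element $e\in k[x']$ invertible on $U$, with two properties. The scheme $D\cap U$ is finite over $k[x'][1/e]$, and its ring of functions is generated over $k[x'][1/e]$ by $x_d$.

Multiply $x_d$ by a power of $e$ so that its restriction to $D\cap U$ is integral over $k[x']$. Then replace $x_d$ by $x_d+1/e$. The map is still étale, and on $D\cap U$ the integral equation becomes
$$(ex_d-1)^n+c_1e(ex_d-1)^{n-1}+\dots+c_ne^n=0,\qquad c_i\in k[x'].$$
So $e$ is invertible in the image of $R=k[x',x_d]$, and $R\to\mathcal O(D\cap U)$ is onto. Its kernel is radical of pure height one, hence principal, say $(q)$.

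The divisor $\{q=0\}\subset U$ is étale over $\operatorname{Spec}R/q$, and the section $D\cap U$ is open and closed in it. Remove the rest of this divisor from $U$. Then lemma A.1 applies to $R\to\mathcal O(U)$. Since $R$ is a polynomial ring, $y|_U$ is polynomial. ∎

*Proof of proposition 2.3 (1).* By lemma A.2, applied to the identity of $Y$, it suffices to show that the generic point $\eta$ of $Y$ is polynomial.

Since $X$ is proper, the rational retraction extends to a morphism $r:\mathbf P^N-V\to X$, where $V$ is closed of codimension at least two. We have $\pi\eta=r(\xi)$ for some $\xi\in k(Y)^N$ outside $V$. As $k$ is infinite, there is $b\in k^N$ such that the line through $b$ and $\xi$ misses $V$. Choose a polynomial $e$ which vanishes on the cone over $V$ with vertex $b$, but not at $\xi$. Then
$$(v,t)\mapsto r\big(b+te(v)(v-b)\big)$$
is a morphism $\mathbf A^{N+1}\to X$ through which $\pi\eta$ factors.

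The pullback of $Y$ to $\mathbf A^{N+1}$ is isomorphic to a vector bundle, hence is a quotient of a trivial bundle. So $\eta$ is polynomial. ∎

### A.2. Moving a path

Cover $Y$ by charts $(e_l,i_l,g_l)$ for $1\le l\le r$, with associated morphisms $s_l$ as in (2.1). Put
$$\mathbf s(y,v_1,\dots,v_r)=s_r(\cdots s_1(y,v_1)\cdots,v_r).$$

**Lemma A.3.** *There are $\phi\in\mathcal O(Y\times Y)$, equal to $1$ on the diagonal, and a vector $\mathbf v$ with entries in $\mathcal O(Y\times Y)[1/\phi]$, vanishing on the diagonal, such that $\mathbf s(a,\mathbf v(a,b))=b$.*

*Proof.* We prove the following assertion by induction on $l$. Let $R$ be noetherian, let $I$ be an ideal contained in its Jacobson radical, and let $a,b\in Y(R)$ be congruent modulo $I$. If $e_1(b),\dots,e_l(b)$ generate $R$, then $b$ is obtained from $a$ by applying $s_1,\dots,s_l$ with parameters in $I$.

For $l=0$ the ring is zero. For the inductive step, put $\varepsilon=e_l(b)$ and write $i_l=i'/e_l^m$ with $i'$ regular on $Y$. Apply the induction hypothesis modulo a high power of $\varepsilon$, and lift the parameters to $I$. By the Artin–Rees lemma, we reach a point $a'\equiv b$ modulo $\varepsilon^nI$, with $n$ as large as we wish.

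Then $\varepsilon'=e_l(a')$ is a unit multiple of $\varepsilon$. We can therefore write
$$\varepsilon'^{\,m}i'(b)-\varepsilon^mi'(a')=\varepsilon^m\varepsilon'^{\,m+M}v,$$
where $M$ is the exponent in (2.1) and $v$ has entries in $\varepsilon^{n-2m-M}I$. The points $s_l(a',v)$ and $b$ agree over $R[1/\varepsilon]$ and modulo $\varepsilon^{n-2m-M}$. The $\varepsilon$-torsion of $R$ is bounded, so they are equal for large $n$.

Apply the assertion to $(1+I)^{-1}\mathcal O(Y\times Y)$, where $I$ is the ideal of the diagonal. ∎

**Lemma A.4.** *Let $A$ be smooth and $h\in Y(A[t])$. There is a morphism $\tilde h:\operatorname{Spec}A\times Y\times\mathbf A^1\to Y$ with*
$$\tilde h(y,0)=y,\qquad\tilde h(h(0),t)=h(t),$$
*and such that $\tilde h(y,t)\equiv y$ modulo any ideal of $A$ modulo which $h$ is constant.*

*Proof.* The function $\phi'=\phi(h(0),y)$ is a non-zero-divisor in $A\otimes\mathcal O(Y)$. After inverting it, the path
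$$H(t)=\mathbf s\big(h(t),\mathbf v(h(0),y)\big)$$
starts at $y$. Its nonconstant coefficients lie in the ideal generated by those of $h$. Take $\tilde h=H(\phi'^{\,M}t)$ with $M$ large. At $y=h(0)$ we have $\phi'=1$ and $\mathbf v=0$, so we recover $h$. ∎

### A.3. Paths over a field

**Lemma A.5.** *Let $E$ be the function field of a smooth variety, and let $h\in Y(E[t])$. Then $h(t)=\Phi(w,t)$ for some $k$-morphism $\Phi:\mathbf A^N\times\mathbf A^1\to Y$ and some $w\in E^N$.*

*Proof.* Write $E=k'(\theta)$, where $k'=k(x_1,\dots,x_d)$ is purely transcendental and $\theta$ has separable minimal polynomial $p(x)$. The ring $P=k'[x]_{(p)}$ is a local ring of $\mathbf A^{d+1}$ with residue field $E$. We first lift $h$ to $Y(P[t])$.

A chart around $h(0)$ gives $h=g(v)$, where $v\in E[t][1/m]^N$ for some $m\in E[t]$ with $m(0)=1$. Put $P'=P\otimes_{k'}E$ and
$$c=\frac{p(x)}{(x-\theta)p'(\theta)}\in P',\qquad b=(x-\theta)\,m(ct)\in P'[t].$$

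Extend scalars from $k'$ to a splitting field of $p$. We claim that the conjugates $b_i=(x-\theta_i)m_i(c_it)$ of $b$ are pairwise comaximal.

- At $x=\theta_l$, every $b_i$ with $i\ne l$ is a nonzero constant, since $c_i$ vanishes there.
- Over the generic point of the $x$-line, the roots of $b_i$ have the form $\alpha/c_i$, with $\alpha$ nonzero and algebraic over $k'$. For $i\ne l$ the ratio $c_i/c_l$ is transcendental over $k'$, so $b_i$ and $b_l$ have no common root.

Let $q\in P[t]$ be the norm of $b$. By the Chinese remainder theorem and faithful flatness, $P[t]/q\cong P'[t]/b$, and $q=bu$ with $b$ and $u$ comaximal. Apply lemma A.1 to $P[t]\to P'[t][1/u]$ and the point $h(ct)$. Setting $W=0$ gives $H\in Y(P[t])$ congruent to $h(ct)$ modulo $b$. Its reduction at $x=\theta$ is $h$.

The path $H$ is defined over a principal open set $\{e\ne0\}$ of $\mathbf A^{d+1}$, with $e$ nonzero in $E$. Let $\mathbf x$ denote the coordinates of $\mathbf A^{d+1}$. By lemma A.4 and rescaling,
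$$\Phi(v',\mathbf x,\lambda,t)=\tilde H\big(\mathbf x,g(v'),e(\mathbf x)^M\lambda t\big)$$
is defined on a whole affine space when $M$ is large. We recover $h$ by taking $v'=v(0)$, $\mathbf x=(x_1,\dots,x_d,\theta)$ and $\lambda=e^{-M}$. ∎

### A.4. Patching

We use the following observation twice. Let $h\in Y(R[t])$, and let $\lambda_1+\dots+\lambda_r=1$ in $R$. Suppose that there are sprays $S_l$ and vectors $w_l$ over $R$ such that
$$h(u+\lambda_lt)=S_l\big(h(u),(w_l,u),t\big)\quad\text{in }Y(R[u,t]). \tag{A.1}$$
Applying successively the maps $y\mapsto S_l(y,(w_l,(\lambda_1+\dots+\lambda_{l-1})t),t)$ takes $h(0)$ to $h(t)$. So $h(t)=S(h(0),w,t)$, where $w=(w_l,\lambda_l)_l$ and the spray $S$ depends only on the $S_l$.

**Lemma A.6.** *If $A$ is smooth and $h\in Y(A[t])$, then $h(t)=S(h(0),w,t)$ for some spray $S$ and some $w\in A^N$.*

*Proof.* Embed $Y$ in an affine space. Paths of bounded degree then form an affine scheme of finite type. By lemmas A.5 and A.2, $\operatorname{Spec}A$ is covered by principal open sets on which $h(t)=\Phi(w/e,t)$, where $w\in A^N$ and $e$ defines the open set.

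Apply lemma A.4 to the path $t\mapsto\Phi(W,u+t)$ over $k[W,u]$. This gives a $k$-morphism $\Psi$ with
$$\Psi(y,W,u,0)=y,\qquad\Psi(\Phi(W,u),W,u,t)=\Phi(W,u+t).$$
Let $\varepsilon$ be a new variable. For large $M$, the map $\Psi(y,W/\varepsilon,u,\varepsilon^Mt)$ is regular everywhere and congruent to $y$ modulo $\varepsilon$. At $(y,W,\varepsilon)=(h(u),w,e)$ its value is $h(u+e^Mt)$. Indeed, this holds both over $A[1/e]$ and modulo $e$, and $A$ is reduced.

Thus (A.1) can be satisfied for any $\lambda_l\in e^MA$, on including a quotient $\lambda_l/e^M$ among the parameters. Finitely many of these ideals generate $A$. ∎

*Proof of proposition 2.3 (2).* Let $K_1,\dots,K_r$ be the maximal simplices of $K$. Define
$$K'=\bigcup_{\varnothing\ne I\subset\{1,\dots,r\}}\Big(\bigcap_{l\in I}K_l\Big)\times\Delta[I]\ \subset\ K\times\Delta[r-1],$$
where $\Delta[I]$ is the face spanned by $I$. This is the homotopy colimit of the cover. So $K'\to K$ is a weak equivalence, and remains one over any subcomplex.

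The barycentric coordinates of $\Delta[r-1]$ give simplicial maps $\lambda_l:K'\to\operatorname{Sing}\mathbf A^1(k)$ with sum $1$. On each simplex of $K'$, either $\lambda_l=0$ or the simplex lies over $K_l$.

On $K_l\cong\Delta[m]$, apply lemma A.6 to the path $t\mapsto p(u+t)$ over $A[\Delta^m][u]$. This gives
$$p(u+t)=S'_l(p(u),w_l(u),t).$$
The coefficients of $w_l(u)$ extend to $K$, because $\operatorname{Sing}\mathbf A^1(A)$ is a contractible Kan complex. Then
$$p(u+\lambda_lt)=S'_l(p(u),w_l(u),\lambda_lt)$$
holds on every simplex of $K'$. Taking $\lambda_l$ and the coefficients of $w_l$ as parameters, we obtain (A.1), compatibly on all simplices. ∎

## Appendix B. Naive homotopies on affine schemes

We prove proposition 2.4.

### B.1. Filling horns

For (1), let $y_l$ be the prescribed value on $t_l=0$. Start with $y_1$, extended constantly in $t_1$. Suppose that $H$ has the prescribed values on $t_i=0$ for all $i<l$. View $H$ as a path in $t_l$, and replace it by $\tilde H(y_l,t_l)$, using lemma A.4.

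The new map equals $y_l$ on $t_l=0$. It is unchanged on $t_i=0$ for $i<l$, because there $y_l=H|_{t_l=0}$. This proves the lifting assertion by induction. The Kan condition follows, since a horn in $\Delta^m$ is a union of coordinate hyperplanes.

For (2), write the horn as $V=\{t_1\cdots t_m=0\}\subset\mathbf A^m_A$. We must extend a map given on $(V\times\mathbf A^1)\cup(\mathbf A^m_A\times\{0,1\})$. By (1), there is a map $H$ with the correct values on $V\times\mathbf A^1$ and at $t=0$. Let $y=H(1)$, and let $y'$ be the prescribed value at $t=1$. These agree on $V$.

Put $t'=(t_1,\dots,t_{m-1})$. By (1), there is a map $F(t',\alpha,\beta)$ equal to

- $y(t',\alpha)$ on $\beta=0$;
- $y'(t',\beta)$ on $\alpha=0$;
- $y(t',\alpha+\beta)$ on $t_i=0$, for each $i<m$.

Then $h(t)=F(t',(1-t)t_m,tt_m)$ is a path from $y$ to $y'$ which is constant over $V$. The map $\tilde h(H(t),t)$ is the required extension. ∎

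### B.2. Excision

For (3), we use the criterion of [AHW, proposition 2.1.3]. Together with (J), it reduces us to the following statement. Let $A\to B$ be an étale morphism of smooth algebras, and let $e\in A$ satisfy $A/e\cong B/e$. Then $\operatorname{Sing}Y(A)$ is the homotopy fibre product of
$$\operatorname{Sing}Y(A[1/e])\to\operatorname{Sing}Y(B[1/e])\leftarrow\operatorname{Sing}Y(B).$$

We may assume that $A$ is a domain and $e\ne0$. Then
$$A=A[1/e]\times_{B[1/e]}B\qquad\text{and}\qquad B[1/e]=A[1/e]+e^MB\quad\text{for all }M.$$

By part (2), the homotopy fibre product is the simplicial set $\mathcal P$ of pairs $(y,h)$, where $y$ is defined over $A[1/e]$ and $h$ is a path over $B[1/e]$ from $y$ to a point defined over $B$. We omit the simplex variables from the notation.

Let $\mathcal P_0\subset\mathcal P$ consist of the pairs for which the whole path is defined over $B$. For these, $y$ is defined over $A$. The homotopy $h(\nu t)$ retracts $\mathcal P_0$ onto $\operatorname{Sing}Y(A)$. By simplicial approximation, it remains to deform every simplicial map of pairs $(K,L)\to(\mathcal P,\mathcal P_0)$, with $K$ a finite complex, into $\mathcal P_0$.

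By proposition 2.3 (2), after replacing $(K,L)$ by an equivalent pair, we may assume that $h(t)=S(y,w,t)$ with $w$ defined over $B[1/e]$. By rescaling, choose $M$ so large that $S(y,w+e^MW,1)$ is defined over $B$ on $K$, and $S(y,w+e^MW,t)$ is defined over $B$ on $L$.

Apply a $k$-linear section of $A[1/e]\oplus e^MB\to B[1/e]$ to the coefficients of $w$. This gives a simplicial map $w'$ defined over $A[1/e]$ such that $w'-w$ has coefficients in $e^MB$. The formula
$$\big(y,\ S(y,w+\nu(w'-w),t)\big)$$
is a homotopy of maps of pairs. At its end, the path $h'$ is defined over $A[1/e]$, so that $h'(1)$ is defined over $A$. On $L$, the whole of $h'$ is defined over $A$.

Finally, $\big(h'(\nu),\ h'(\nu+(1-\nu)t)\big)$ is a homotopy of maps of pairs which ends in $\mathcal P_0$. ∎
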